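\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\MM}{\mathcal{M}}

\begin{document}

\title[Directional transience implies linear speed]{Directional transience implies linear speed for planar random walks excited along a line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Put a pile of cookies on each vertex of $\mathbb{Z}^2$. At every visit to a vertex a walker eats the top cookie, which tells him with what probabilities to choose his next step. Some cookies push to the right and others to the left, and the piles may be infinite and random, but no cookie pushes up or down. We show that such a walker has only two options. Either his horizontal coordinate oscillates forever, or he has linear speed and satisfies a central limit theorem.

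A single cookie pushing to the right gives the excited random walk of Benjamini and Wilson \cite{BW03}, who proved that it is transient to the right. Kozma \cite{K05} improved this to linear speed, B\'erard and Ram\'irez \cite{BR07} proved a central limit theorem, and \cite{MPRV12} extended these results to more general walks. Zerner \cite{Z06} proved directional transience for any number of cookies that all push the same way. In all this work the trace of the walker can slow him down, but it never pushes him back.

With cookies of both signs it does, and much less is known. On $\mathbb{Z}$, with boundedly many cookies of mean total drift $\delta$, the walk is transient when $|\delta|>1$ but has linear speed only when $|\delta|>2$ \cite{BS08,KZ08}. In high dimension $\delta$ does not even determine the direction of motion \cite{KZ08}. In any dimension a directionally transient walk has a limiting speed in that direction, and the survey \cite[Theorem 4.6 and \S5]{KZ13} singles out as the challenge to decide whether this speed is positive.

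When all cookies in a pile are identical the model is random walk in random environment, and the assertion that the speed is positive for $d\ge2$ is the ballisticity conjecture. It was proved under quantitative forms of transience in \cite{S02,BDR14} and recently in full \cite{O26}. Those proofs study the Markov chain in a frozen environment, which a cookie walk does not have. We prove the corresponding statement for planar cookie walks whose drifts lie on one line, with no restriction on the number, signs or strengths of the cookies beyond uniform ellipticity. We do not settle drifts that span the plane, or dimensions above two.

Here is the idea. Regeneration times \cite{SZ99} cut the walk into i.i.d.\ blocks. The width of a block has finite mean for soft reasons, and we need the same for its duration. Since the vertical coordinate is a martingale, a block lasting $n$ steps is about $\sqrt n$ tall, so the danger comes from blocks that are tall and narrow. To exclude them we sample all steps in advance as stacks of arrows, and release a second walker from the left, above the trace of the first. If he crosses the strip containing the block, then Wilson's cycle popping \cite{W96} shows that the first walker cannot get past his path without being swept out of the strip. This gives a recursion over scales with just enough room to prove linear speed. The same barriers then show that the walker is swept forward at every scale, and so cannot retreat at linear speed. This yields all moments.

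As in \cite{K05}, the argument is an induction on scales with a mechanism for recovering from failures, but barriers take the place of tan points. Planarity was used for random environments by Zerner and Merkl \cite{ZM01}, and Allasia \cite[\S5.1]{A23} proved a barrier property for coupled planar walks by removing loops. Lemma \ref{lem:barrier} is a version of that property. Our bookkeeping with irreducible bridges follows Kesten \cite{Ke63}.

\section{Preliminaries}

\begin{defn*}
A \textbf{cookie environment} is a family of probability measures $\omega(x,j,\cdot)$ on the four unit vectors of $\mathbb{Z}^2$, indexed by $x\in\mathbb{Z}^2$ and $j\ge1$. The excited random walk $X$ starts at $0$, and on its $j$-th visit to $x$ it moves to $x+e$ with probability $\omega(x,j,e)$. We take $\omega$ random and assume that
\begin{enumerate}
\item[(i)] the piles $\omega(x,\cdot,\cdot)$, $x\in\mathbb{Z}^2$, are i.i.d.;
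\item[(ii)] for some $\kappa>0$, always $\omega(x,j,e)\ge\kappa$;
\item[(iii)] for some fixed unit vector $u\in\mathbb{R}^2$, always $\sum_e\omega(x,j,e)\,e\cdot u=0$.
\end{enumerate}
We denote by $\PP$ the law of the walk averaged over $\omega$.
\end{defn*}

Deterministic piles are allowed, and horizontal drifts correspond to $u=(0,1)$.

\begin{thm*}
Assume (i)--(iii), and that $\PP(X_n\cdot\ell\to\infty)>0$ for some unit vector $\ell$. Then there is a deterministic $v$ with $v\cdot\ell>0$ such that $X_n/n\to v$ almost surely. Moreover, the time between consecutive regenerations has all moments, and under $\PP$ the process $(X_{\lfloor nt\rfloor}-ntv)/\sqrt n$ converges in law to a planar Brownian motion with nondegenerate covariance.
\end{thm*}

\begin{cor*}
Under (i)--(iii), either $X_n/n$ converges almost surely to a nonzero constant, or for every $\ell\ne0$, almost surely $\limsup X_n\cdot\ell=\infty$ and $\liminf X_n\cdot\ell=-\infty$.
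\end{cor*}

For example, Holmes \cite{H12} studied the walk that is pushed right at first visits and left at all later ones, and asked whether its first coordinate is recurrent when its speed vanishes. In the plane, for elliptic parameters, the corollary says that it is.

We call $Z(x)=x\cdot\ell$ the \textbf{level} of $x$ and $Y(x)=x\cdot u$ its \textbf{height}, and write $Z_n=Z(X_n)$, $Y_n=Y(X_n)$. The part of the walk between times $s$ and $t$ is $X[s,t]$. Paths are identified with their translates, $|\gamma|$ is the number of steps of $\gamma$, and $\PP(\gamma)$ is the probability that the walk begins with $\gamma$. The letters $C$ and $c$ stand for positive constants that may change from line to line. They depend on $\ell$ and the law of $\omega$, and on other parameters when we say so. Numbered constants keep their values.

Given $\omega$, put at each $x$ a stack of independent arrows, the $j$-th with law $\omega(x,j,\cdot)$. The walk follows the top arrow at its position and discards it. After averaging, the stacks are i.i.d., and given the first $j-1$ arrows of a stack, the law of the $j$-th is an average of cookies. Suppose we read arrows one at a time, always taking the first unread arrow at a site chosen according to what has been read so far. Then the next arrow has a conditional law satisfying (ii) and (iii). The stacks at \textbf{fresh} sites, where nothing has been read, remain i.i.d.

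In particular, after any history, $Y$ is a martingale with increments bounded by $1$ and conditional variances at least $2\kappa$. Hence
\begin{align}
\PP\big(\max_{k\le n}|Y_k-Y_0|\ge t\sqrt n\big)&\le2e^{-t^2/2},\label{eq:azuma}\\
\PP\big(\max_{k\le n}|Y_k-Y_0|\le h\big)&\le2e^{-cn/h^2}&&(h\ge1),\label{eq:confine}\\
\PP\big(\max_{k\le n}Y_k-Y_0\ge A\sqrt n\big)&\ge c(A)>0&&(n\ge n(A)).\label{eq:rise}
\end{align}
The first bound is Azuma's inequality. The second holds because the expected time to move by more than $h$ is at most $Ch^2$. For the third, optional stopping shows that with probability at least $\frac14$ the martingale rises by $h$ within $Ch^2$ steps. Use this $k=\lceil CA^2\rceil$ times, with $h=A\sqrt n/k$.

Since $Y$ oscillates, the $\ell$ of the theorem is not parallel to $u$. So level and height are linear coordinates on the plane.

\section{Proof}

We assume the hypothesis of the theorem throughout.

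\begin{defn*}
A time is a \textbf{record} of a path if all earlier levels are strictly smaller, and a \textbf{cut} if in addition no later level is smaller. A path is \textbf{positive} if its initial time is a cut. Among finite positive paths,
\begin{itemize}
\item a \textbf{bridge} is one whose last time is a record (length $0$ is allowed);
\item a \textbf{block} is a bridge of nonzero length with no cuts except its ends;
\item a \textbf{piece} is one whose only cut is its initial time.
\end{itemize}
The \textbf{tail} of a path is its part from the last cut on. It is a piece.
\end{defn*}

The cuts of the infinite path $X$ are its regeneration times. A bridge is in a unique way a concatenation of blocks. If $b$ is a bridge and $\gamma$ is positive then $\PP(b\gamma)=\PP(b)\PP(\gamma)$, because the two read arrows at different sites. The \textbf{width} of a block is the level it gains. It is at least $c_0=\min\{|e\cdot\ell|:e\cdot\ell\ne0\}$.

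The first lemma is standard, see \cite{SZ99,KZ13}. We include its short proof.

\begin{lem}\label{lem:regen}
\begin{enumerate}
\item[(a)] Almost surely $Z_n\to-\infty$ or $\sup Z_n=\infty$.
\item[(b)] The probability $\beta$ that $X$ is positive is not zero.
\item[(c)] Under $\hP=\PP(\,\cdot\,|\,X\text{ is positive})$ the walk is a concatenation of i.i.d.\ blocks, each equal to $\gamma$ with probability $\PP(\gamma)$. Under $\PP$, on $\{\sup Z_n=\infty\}$, there is a cut after time $0$. From the first such cut on, the walk has law $\hP$, independently of its past.
\item[(d)] The width $W$ of the first block satisfies $\hE W\le1/\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) uses only (ii). A walk that is infinitely often above some level has infinitely many chances, each bounded below, to go straight up to any other given level.

For (b), there is a finite path $\gamma$ such that with positive probability the walk follows $\gamma$ and then stays in $\{Z\ge0\}$. Take a step $e$ with $e\cdot\ell>0$, and start instead at $-Me$, below all levels of $\gamma$. With positive probability the walk goes straight to $0$ and then follows $\gamma$. This leaves the stacks in $\{Z\ge0\}$ in the same state as $\gamma$ alone does, so with positive probability the walk then stays there.

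For (c), at a record the half plane ahead is fresh, so the record is a cut with conditional probability $\beta$. By L\'evy's zero-one law there are infinitely many cuts on $\{\sup Z_n=\infty\}$. The walk is positive with first blocks $\gamma_1,\dots,\gamma_k$ exactly when it follows them and never goes below the level reached. This has probability $\beta\prod\PP(\gamma_i)$. The same factorization applies after the first cut.

For (d), a positive walk first reaches the half planes $\{Z\ge i\}$, $i=1,\dots,k$, at distinct times, each of which ends a bridge. So the sum of $\PP(b)$ over bridges $b$ gaining less than $k+1$ is at least $\beta k$. This sum is the renewal function of $W$, and the renewal theorem gives (d).
\end{proof}

It is convenient to give the walk an infinite past. Place an infinite sequence of i.i.d.\ blocks one before another, the last ending at the origin at time $0$. Let $0=\sigma_0>\sigma_1>\dotsb$ be the times separating them. This past has left each site finitely many times. Condition each stack to begin with these exits, discard them, and let the walk continue. Call the resulting law $\QQ$.

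The bridge $X[\sigma_k,0]$ equals a given bridge $b$ of $k$ blocks with probability $\PP(b)$. Until the walk goes below the level of $\sigma_k$, it does not feel the earlier blocks. Thus if $b\gamma$ is positive, except perhaps for its last step, then
\begin{equation}\label{eq:Q}
\QQ\big(X[\sigma_k,0]=b,\ X[0,|\gamma|]=\gamma\big)=\PP(b\gamma).
\end{equation}

\begin{lem}\label{lem:records}
Under $\QQ$ there are almost surely infinitely many records after time $0$.
\end{lem}
\begin{proof}
Otherwise, by the proof of Lemma \ref{lem:regen}(a), there are $\theta>0$ and a finite path $\gamma$ such that with probability $\theta$ the walk begins with $\gamma$, time $|\gamma|$ is its last record, and $Z_n\to-\infty$. For large $k$, the level of $\sigma_k$ is below all of $\gamma$. So by \eqref{eq:Q} the following has $\PP$-probability at least $\theta$: the walk follows a bridge of $k$ blocks, then follows $\gamma$, ending at a record, and then goes below level $0$ before its next record. These events are disjoint for different $k$, since the last record before the first visit to $\{Z<0\}$ determines the bridge. This is impossible.
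\end{proof}

We now construct the barriers.

\begin{defn*}
Fix levels $z_1<z_2$ and a band $\{y<Y<y+4h\}$ with $h\ge1$. Let $x$ be a site nearest to the point of level $z_1-2$ and height $y+2h$, and follow the arrows from $x$. Suppose this path gets above level $z_2$ without going below the level of $x$ or moving by more than $h$ in height. Then we stop it there and call it a \textbf{crossing} of the band from $z_1$ to $z_2$.
\end{defn*}

Whether there is a crossing is decided by the arrows in the box $\{z_1-3<Z\le z_2,\ y<Y<y+4h\}$.

\begin{lem}\label{lem:barrier}
Let $\gamma$ be a crossing and $\lambda$ its chronological loop erasure. Let $X$ follow the same stacks as $\gamma$, from the top, starting at a site with height at most $y$ and level in $[z_1,z_2]$. Let $X'$ start at the same site and follow the stacks from which the arrows of the erased loops have been deleted. Then:
\begin{enumerate}
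\item[(a)] $X$ is obtained from $X'$ by inserting closed loops contained in $\gamma$.
\item[(b)] If $X'$ reaches height $y+4h$ within the levels $[z_1,z_2]$, then it hits $\lambda$ on the way. Once it hits $\lambda$, it follows $\lambda$ to its end.
\item[(c)] $X$ cannot reach height $y+4h$ within the levels $[z_1,z_2]$.
\end{enumerate}
The same holds with up and down exchanged.
\end{lem}
\begin{proof}
Suppose some top arrows form a cycle. A walk that first hits the cycle goes once around it and returns to the hitting point. From then on it moves exactly like the walk for which the cycle was deleted beforehand. Each erased loop of $\gamma$ is a cycle of top arrows once the previously erased loops have been deleted. So (a) follows by induction.

After all deletions, the top arrows along $\lambda$ are the steps of $\lambda$. This gives the second claim of (b). The first is planarity: $\lambda$ crosses the parallelogram $[z_1,z_2]\times[y,y+4h]$ in one direction, $X'$ crosses it in the other, and lattice paths that intersect share a site.

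For (c), suppose $X$ reaches a site of height at least $y+4h$ within these levels. This site is not on $\gamma$, so by (a) $X'$ also reaches it within these levels. By (b), $X'$ has before that followed $\lambda$ to a level above $z_2$, a contradiction.
\end{proof}

Let $\operatorname{osc}\gamma$ be the difference between the largest and smallest heights on $\gamma$, and define the \textbf{size} of $\gamma$ as
\[
s(\gamma)=\max\{|\gamma|,(\operatorname{osc}\gamma)^2\}.
\]
Note that $\sqrt s$ is subadditive under concatenation. Let $\tau$ be the length of the first block and put $m(n)=\hE\min(\tau,n)$. Since $\tau<\infty$, we have $n/m(n)\to\infty$. Our first goal is to show that $m$ is bounded.

\begin{lem}\label{lem:cross}
The concatenation of $N$ independent blocks has size greater than $n$ with probability at most $C\sqrt{Nm(n)/n}$. If this bound is at most $\frac12$ and $Nc_0\ge z_2-z_1+3$, then a band of height $4\sqrt n$ whose box is fresh has a crossing from $z_1$ to $z_2$ with probability at least $\beta/2$.
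\end{lem}
\begin{proof}
Let $t=\sqrt{Nm(n)/n}$, which we may assume is at most $1$. By Markov's inequality for the lengths truncated at $n$, the total length exceeds $tn$ with probability at most $t$. By Kolmogorov's inequality, $Y$ moves by $\sqrt n/2$ in its first $tn$ steps with $\PP$-probability at most $4t$, and hence with $\hP$-probability at most $4t/\beta$. This proves the first claim. For the second, a positive walk whose first $N$ blocks have total size at most $n$ provides a crossing.
\end{proof}

The event that a block is long depends on the future of the walk. We replace it by one that does not.

\begin{defn*}
For an integer $n\ge1$, let $\MM_n$ be the set of pieces of size at least $n$, all of whose proper initial segments have tails of size less than $n$. The \textbf{depth} of a path $\gamma$ is $\max_{i\le j}(Z(\gamma_i)-Z(\gamma_j))$. Put
\[
a(n)=\sum_{\pi\in\MM_n}\PP(\pi),\qquad
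d(n,w)=\sum_{\pi\in\MM_n,\ \operatorname{depth}\pi\ge w}\PP(\pi).
\]
\end{defn*}

No element of $\MM_n$ is an initial segment of another, so these sums are probabilities. Every piece of size at least $n$ can be written as $b\pi\gamma$, with $b$ a bridge and $\pi\in\MM_n$. Indeed, take for $b\pi$ the shortest initial segment whose tail has size at least $n$.

\begin{lem}\label{lem:pieces}
\begin{enumerate}
\item[(a)] Every $\pi\in\MM_n$ has size at most $C_1n$.
\item[(b)] $\hP(\tau>n)\le a(n)/\beta$.
\item[(c)] $d(n,w)\le\hP(W\ge w)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Remove the last step of $\pi$. That step destroys all nonzero cuts of the remaining path, so their levels lie in an interval of length $1$, and there are at most $1+1/c_0$ of them. Thus $\pi$ consists of boundedly many blocks, a tail and one step. The tail, and each block without its last step, is the tail of a proper initial segment of $\pi$, and so has size less than $n$. Now use the subadditivity of $\sqrt s$.

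(b) A block longer than $n$, without its last step, is a piece of size at least $n$. So the block has the form $b\pi\gamma$ with $\pi\in\MM_n$. By \eqref{eq:Q}, $\beta\,\PP(b\pi\gamma)$ is the $\QQ$-probability that the past ends with $b$, that the walk continues with $\pi\gamma$, and that it never afterwards goes below the level reached. On this event, $b\pi\gamma$ is the part of the two-sided path between its last cut at or before time $0$ and its next cut. So for fixed $\pi$ these events are disjoint, and their probabilities sum to at most $\PP(\pi)$. Sum over $\pi$.

(c) Under $\QQ$, suppose the walk begins with $\pi\in\MM_n$. Let $t$ be the first record after time $|\pi|$, which exists by Lemma \ref{lem:records}. The last cut of $X(-\infty,t-1]$ is some $\sigma_k$, and $X[\sigma_k,t]$ is a block. By \eqref{eq:Q},
\[
\PP(\pi)\le\sum\PP(b\pi\gamma),
\]
where the sum is over bridges $b$ and paths $\gamma$ such that $b\pi\gamma$ is a block with no record strictly between time $|b\pi|$ and its end.

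A block has at most one such representation. Indeed, $\pi$ is the tail of $b\pi$, so a representation is determined by $|b\pi|$. Suppose there were two, with $|b\pi|<|b'\pi'|$. No record occurs between these times, so the last cut can only have moved back. Then $\pi$ is the tail of a proper initial segment of $\pi'$, contrary to $\pi'\in\MM_n$. Finally, a block containing a path of depth at least $w$ has width at least $w$. Sum over $\pi$.
\end{proof}

The next lemma is the heart of the proof. It says that a large piece is very unlikely to become much larger without backtracking far.

\begin{lem}\label{lem:induct}
For every $p$ there are an integer $L\ge2$ and $\eta>0$ such that, for all sufficiently large $n$,
\[
a(Ln)\le L^{-p}a(n)+d\big(Ln,\ \eta n/m(n)\big).
\]
\end{lem}
\begin{proof}
Let $r$ be a large integer and $L=C_2r^3$, where $C_2$ and $r$ are fixed at the end. The constants $C,c$ in this proof do not depend on $r$. We shall choose $\eta$ depending on $r$. Put $w=\eta n/m(n)$ and take $n$ so large that $w\ge1$.

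Write each element of $\MM_{Ln}$ of depth less than $w$ as $b\pi\gamma$ with $\pi\in\MM_n$. By \eqref{eq:Q}, its probability is the $\QQ$-probability that the past ends with $b$ and the walk continues with $\pi\gamma$. For fixed $\pi$ these events are disjoint. Indeed, on such an event $b\pi\gamma$ is the tail of $X(-\infty,|\pi\gamma|]$. If two of them occurred with different final times, the earlier piece would be the tail of a proper initial segment of the later one, which the definition of $\MM_{Ln}$ forbids.

It therefore suffices to show that for each $\pi\in\MM_n$,
\begin{equation}\label{eq:goal}
\QQ(E\mid X\text{ begins with }\pi)\le L^{-p},
\end{equation}
where $E$ is the event that, for some $k\ge0$ and $t\ge|\pi|$, the path $X[\sigma_k,t]$ is a piece of size at least $Ln$ and depth less than $w$. Note that the conditioning does not change the law of the past. Let $M\ge0$ be the highest level of $\pi$, and put
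\[
z_1=M-w,\qquad z_2=M+(r+1)(w+1),\qquad N=\lceil(z_2-z_1+3)/c_0\rceil.
\]
Thus $N\le Crw$. We define four bad events.

Let $B_1$ be the event that $X[\sigma_N,0]$ has size greater than $n$. By Lemma \ref{lem:cross} its probability is at most $C\sqrt{r\eta}$. Choose $\eta$ so that this bound is at most $e^{-r}$. All visits of the past to levels above $z_1-3$ belong to its last $N$ blocks. So outside $B_1$, by Lemma \ref{lem:pieces}(a), all sites with
\begin{equation}\label{eq:fresh}
Z>z_1-3,\qquad|Y|>C_3\sqrt n,\qquad\text{where }C_3=1+\sqrt{C_1},
\end{equation}
are fresh at time $|\pi|$.

Let $S_i$ be the first time the walk reaches level $M+i(w+1)$ or more. For $i\ge1$ this is a record after time $|\pi|$. Let $B_2$ be the event that $S_{r+1}<\infty$ and that, for each $1\le i\le r$, the walk goes below $Z_{S_i}$ between times $S_i$ and $S_{i+1}$. Its probability is at most $(1-\beta)^r$.

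Stack $r$ bands of height $4\sqrt n$ directly above height $C_3\sqrt n$, and $r$ more directly below height $-C_3\sqrt n$. Let $B_3$ be the event that, in the stacks as they are at time $|\pi|$, either none of the upper bands or none of the lower bands has a crossing from $z_1$ to $z_2$. The $2r$ boxes are disjoint, and outside $B_1$ they are fresh by \eqref{eq:fresh}. By Lemma \ref{lem:cross}, the probability of $B_3\setminus B_1$ is at most $2(1-\beta/2)^r$.

Let $B_4$ be the event that $|Y|\le(C_3+4r)\sqrt n$ during the $r^3n$ steps after time $|\pi|$. By \eqref{eq:confine} its probability is at most $2e^{-cr}$.

Suppose that $E$ occurs, with given $k$ and $t$, and that no $B_i$ does. The bound on the depth shows that $X[|\pi|,t]$ stays above level $z_1$. It also gives $k\le N$: if $k\ge1$ the walk has gone below the level of $\sigma_{k-1}$, so $(k-1)c_0<w$.

Next, $X[|\pi|,t]$ stays at or below level $z_2$. Otherwise $S_{r+1}\le t$. No $S_i$ is a cut of $X[\sigma_k,t]$, so the walk goes below each $Z_{S_i}$ between times $S_i$ and $t$. For $i\le r$ it must do so before $S_{i+1}$, because $Z_{S_{i+1}}-Z_{S_i}>w$. This is the event $B_2$.

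Since $B_3$ fails, Lemma \ref{lem:barrier}(c) now shows that $|Y|\le(C_3+4r)\sqrt n$ on $[|\pi|,t]$. Since $B_4$ fails, $t-|\pi|<r^3n$. Hence $X[\sigma_k,t]$ has length at most $(1+C_1+r^3)n$ and oscillation at most $2(C_3+4r)\sqrt n$. For a suitable integer $C_2$ its size is less than $C_2r^3n=Ln$, a contradiction.

So the left side of \eqref{eq:goal} is at most $Ce^{-cr}$, which is less than $(C_2r^3)^{-p}$ when $r$ is large.
\end{proof}

\begin{lem}\label{lem:mean}
$\hE\tau<\infty$.
\end{lem}
\begin{proof}
Take $L$ and $\eta$ from Lemma \ref{lem:induct} with $p=2$. Let $n_i=L^in_0$ with $n_0$ large, and put
\[
q_i=\frac{n_i}{m(n_i)},\qquad x_i=q_i\,a(n_i),\qquad y_i=q_i\,\hP(W\ge\eta q_i).
\]
Since $q_{i+1}\le Lq_i$, Lemmas \ref{lem:induct} and \ref{lem:pieces}(c) give
\begin{equation}\label{eq:x}
x_{i+1}\le x_i/L+Ly_i.
\end{equation}
Also $m(n_{i+1})-m(n_i)\le Ln_i\hP(\tau>n_i)$, so Lemma \ref{lem:pieces}(b) gives
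\begin{equation}\label{eq:m}
1\le\frac{m(n_{i+1})}{m(n_i)}\le1+\frac L\beta\,x_i.
\end{equation}

We use these inequalities twice. First, $q_i\to\infty$ and $\hE W<\infty$, so $y_i\to0$. By \eqref{eq:x}, $x_i\to0$, and by \eqref{eq:m}, $q_{i+1}/q_i\to L$. Second, now that $q_i$ is known to grow geometrically,
\[
\sum_iy_i=\hE\sum_{i:\,q_i\le W/\eta}q_i\le C\,\hE W<\infty.
\]
By \eqref{eq:x}, $\sum x_i<\infty$, and by \eqref{eq:m}, $m$ is bounded.
\end{proof}

This proves linear speed on the event $\{Z_n\to\infty\}$. To get the rest we need a better bound on $d(n,w)$.

Since $m$ is bounded, Lemma \ref{lem:cross} gives a constant $C_4\ge1$ such that, for every integer $j\ge1$, a fresh band of height $4\sqrt{C_4j}$ has a crossing between any two given levels at distance at most $2j$ with probability at least $\beta/2$. Partition the plane into bands of this height, and call them \textbf{$j$-bands}. We say that a time $T$ is \textbf{$(A,j)$-thin} if the sites visited up to time $T$ whose levels lie in $[Z_T-2j,Z_T+2j]$ meet at most $A$ of the $j$-bands.

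\begin{lem}\label{lem:sweep}
For every integer $A$ there is $\theta(A)>0$ such that the following holds for all sufficiently large $j$. If a stopping time $T$ is $(A,j)$-thin, then with conditional probability at least $\theta(A)$ the walk subsequently reaches $\{Z\ge Z_T+j\}$ before $\{Z\le Z_T-j\}$.
\end{lem}
\begin{proof}
One of the $A$ bands directly above that of $X_T$ is unvisited at the levels in question. With probability at least $\beta/2$ it has a crossing $\gamma$ from $Z_T-j/2$ to $Z_T+j$. Read the arrows of $\gamma$, and start the walk $X'$ of Lemma \ref{lem:barrier} at $X_T$.

At a site outside $\lambda$, all arrows read by $\gamma$ have been deleted. So until it hits $\lambda$, the walk $X'$ uses only unread arrows. Continue it after the hitting time by independent simple random walk steps. Given $\gamma$, the height of the continued walk is a martingale to which \eqref{eq:rise} applies. With probability bounded below in terms of $A$, it rises by $4(A+1)\sqrt{C_4j}$ within $j/4$ steps.

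During these steps the level changes by at most $j/4$. So by Lemma \ref{lem:barrier}(b), $X'$ hits $\lambda$ during them, and then follows it above level $Z_T+j$. By Lemma \ref{lem:barrier}(a), $X$ arrives at the same site having visited only sites of $\gamma$ and of this part of $X'$. All of these have level above $Z_T-j/2-3$.
\end{proof}

\begin{lem}\label{lem:retreat}
For every $K\ge1$ there are $C$ and $c$, depending on $K$, such that for all $w\ge1$,
\[
\PP\big(Z_t\le Z_s-w\text{ for some }s<t\le Kw\big)\le Ce^{-cw}.
\]
\end{lem}
\begin{proof}
By a union bound we may fix $s$. Call the resulting event $F$. Let $j$ be large and $w\ge100j$. Put $I=\lfloor w/2j\rfloor$ and
\[
T_i=\min\{t\ge s:Z_t\le Z_s-2ij\},\qquad0\le i\le I.
\]
On $F$ we have $T_I\le Kw$.

We first show that many $T_i$ are thin. Cover $[0,Kw]$ by $\lceil Kw/j\rceil$ time intervals of length $j$. During one of them the walk meets at most four of the strips $\{|Z-Z_{T_i}|\le2j\}$. It meets at most $2+V$ of the $j$-bands, where $V\sqrt j$ is the oscillation of $Y$ in that interval. By \eqref{eq:azuma}, the conditional expectation of $e^V$ given the earlier intervals is bounded by an absolute constant. So outside an event of probability $e^{-w/j}$, the sum of the $V$'s is at most an absolute constant times $Kw/j$, and so is the number of visited pairs of a strip and a band. Choose $A$ to be a sufficiently large multiple of $K$; it does not depend on $j$. Then on $F$, outside this event, at least $w/3j$ of the times $T_0,\dots,T_{I-1}$ are $(A,j)$-thin.

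Call $i<I$ \textbf{successful} if $T_i$ is finite and $(A,j)$-thin, and the walk then reaches $\{Z\ge Z_{T_i}+j\}$ before $\{Z\le Z_{T_i}-j\}$. This is decided by time $T_{i+1}$. By Lemma \ref{lem:sweep} and Azuma's inequality, outside a further event of probability $e^{-cw/j}$, there are on $F$ at least $\theta(A)w/6j$ successful indices.

For a successful $i$, the walk spends at least $j/3$ times of $[T_i,T_{i+1})$ at levels in $[Z_{T_i}+j/2,Z_{T_i}+j]$ before going down to $Z_{T_i}-j$. At each such time $t$,
\begin{equation}\label{eq:gap}
Z_t-\min_{s\le k\le t}Z_k\in[j/2,2j].
\end{equation}
So on $F$, outside an event of probability $2e^{-cw/j}$, at least $\theta(A)w/18$ times $t\le Kw$ satisfy \eqref{eq:gap}.

Apply this with $j=5j_0,5^2j_0,\dots,5^rj_0$, where $j_0$ is large and $r>18(K+1)/\theta(A)$. These scales do not depend on $w$, and their intervals $[j/2,2j]$ are disjoint. If $F$ occurred and none of the exceptional events did, there would be more than $(K+1)w$ times in $[0,Kw]$. Hence $\PP(F)\le Ce^{-cw}$.
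\end{proof}

\begin{proof}[Proof of the theorem]
By Lemmas \ref{lem:regen}(c) and \ref{lem:mean} and the law of large numbers, on $\{\sup Z_n=\infty\}$ we have
\[
X_n/n\to v:=\hE X_\tau/\hE\tau,\qquad v\cdot\ell>0.
\]
If $Z_n\to-\infty$ with positive probability, the same argument applies to $-\ell$. Then with positive probability $Z_n/n$ has a negative limit, contradicting Lemma \ref{lem:retreat}. So by Lemma \ref{lem:regen}(a), $X_n/n\to v$ almost surely.

For the moments, fix $p$ and take $L$ and $\eta$ from Lemma \ref{lem:induct}. Elements of $\MM_{Ln}$ have length at most $C_1Ln$, and $\eta n/m(n)\ge\eta n/\hE\tau$. So Lemma \ref{lem:retreat} bounds the last term in Lemma \ref{lem:induct}, and
\[
a(Ln)\le L^{-p}a(n)+Ce^{-cn},
\]
with constants depending on $p$. Hence $n^pa(n)$ is bounded along $n=L^in_0$. By Lemma \ref{lem:pieces}(b), $\hP(\tau>n)\le Cn^{-p}$ for all $n$.

In particular, the increments $X_\tau-v\tau$ of successive blocks are i.i.d., centred and square integrable. The longest of the first $n$ blocks has length $o(\sqrt n)$ almost surely. Donsker's theorem, with the time change given by the law of large numbers, yields the invariance principle. The covariance is that of $X_\tau-v\tau$ divided by $\hE\tau$.

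It remains to check that this is nondegenerate. Suppose $\xi\cdot(X_\tau-v\tau)=0$ almost surely under $\hP$. Choose perpendicular steps $e,f$ with $e\cdot\ell>0$ and $f\cdot\ell\ge0$. The step sequences $(e)$ and $(e,-e,e,e)$ are blocks, so $\xi\cdot e=\xi\cdot v=0$. One of $(f)$ and $(f,e)$ is a block, so $\xi\cdot f=0$. Thus $\xi=0$.
\end{proof}

\begin{proof}[Proof of the corollary]
If the hypothesis of the theorem holds for some direction, we are in the first case. If it holds for none, apply Lemma \ref{lem:regen}(a), which does not use that hypothesis, to $\ell$ and $-\ell$.
\end{proof}

\end{document}
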